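\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Dc}{\mathcal D}
\newcommand{\g}{\mathsf g}
\newcommand{\m}{\mathsf m}
\newcommand{\sH}{\mathsf H}
\newcommand{\hM}{\widehat M}

\title{Brownian loop-catchers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $\lambda$-loop-catcher of a Brownian path is a random closed set that acquires the law of the Brownian trace when one adds the loops meeting it in an independent Brownian loop soup of intensity $\lambda$. We determine when it exists on an arbitrary transient Riemannian manifold, and in particular in an arbitrary Greenian Euclidean domain. In dimensions two and three it exists if and only if $\lambda\le1$, and its law is unique among all random closed sets. In higher dimensions it is the trace itself. The loop-catchers decrease with $\lambda$ to a simple curve at $\lambda=1$, and in $\R^3$ their Hausdorff dimension is at most $2-c\lambda$. The classification extends to diffusions with sub-Gaussian heat kernels and spectral dimension at least two.

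The proof uses no lattice. We find an exact finite Markov chain inside Brownian motion and show, from local Green function bounds alone, that its loop erasures are hittable. Non-existence for $\lambda>1$ follows from a comparison principle that places any solution inside the simple curve.
\end{abstract}

\section{Introduction}

A random walk can be rebuilt from its loop erasure by attaching the loops that meet it in an independent loop soup of intensity one. Sapozhnikov and Shiraishi~\cite{SS} showed that this decomposition survives in the scaling limit in dimensions two and three, and conjectured that it characterizes the limit of loop-erased random walk (LERW). Cai~\cite{Cai} posed the corresponding problem at every intensity $\lambda$ and named its solution the \emph{Brownian loop-catcher}. For the Brownian excursion in a bounded Jordan domain, \cite[Theorem~1.1]{Cai} states that a compact connected solution exists exactly when $\lambda\le1$, and that its law is unique. Cai, Li and Shiraishi~\cite{CLS} then proved existence and uniqueness for $\lambda\le 1$ for Brownian motion stopped on leaving a bounded Lipschitz domain in $\R^3$.

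These results leave two gaps. The planar proof of non-existence compares the two sides of the set with SLE curves and has no spatial analogue, and the theorems of~\cite{CLS} do not cover $\lambda>1$. Moreover, both constructions rest on estimates for simple random walk on $\Z^2$ or $\Z^3$, which do not reach curved spaces. In this paper we close both gaps.

\subsection{The sharp range of intensities}

Let $M$ be a connected Riemannian manifold without boundary, of dimension $d\ge2$ and not necessarily complete. Assume that Brownian motion $W$ on $M$, killed at infinity, is transient. Let $p(t,x,y)$ be its heat kernel, $\mathbf P^t_{x,y}$ its bridge of duration $t$, and $G_U$ its Green function in an open set $U$, with $G=G_M$. Put
\[
\mu_{x,y}=\int_0^\infty p(t,x,y)\mathbf P^t_{x,y}\,dt,\qquad
\mu=\int_M\int_0^\infty \frac{p(t,x,x)}t\,\mathbf P^t_{x,x}\,dt\,dx .
\]
The \emph{bridge} from $x$ to $y\neq x$ has law $\mu_{x,y}/G(x,y)$, and $\mu$ is the Brownian loop measure~\cite{LW}. By a \emph{Brownian path} $\gamma$ we mean one of the following:
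\begin{enumerate}[label=(\alph*)]
\item a bridge between two distinct points of $M$;
\item Brownian motion from a point of $M$, run for its whole lifetime, or its Doob transform by a positive harmonic function;
\item when $M$ is a bounded domain in $\R^d$, a Brownian excursion between two given distinct points of $\partial M$.
\end{enumerate}
In (c) we allow any continuous random path between these points that otherwise lies in $M$ and has the following property. It also holds in (a) and (b), by the last-exit decomposition.
\begin{itemize}
\item[(B)] If $\gamma$ visits a compact set $F\subset M$, then its portion between the first and last visits is, given its endpoints, a bridge.
\end{itemize}
Let $\hM$ be the one-point compactification of $M$ in cases (a) and (b), and the Euclidean closure in case (c). Then $\gamma$ is a curve in $\hM$ between two distinct deterministic \emph{ends}. Let $\Gamma$ be its trace in $M$.

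Write $m(K,A)$ for the $\mu$-mass of the loops meeting both $K$ and $A$, and put
\[
H_\lambda(K,A)=\one_{\{K\cap A=\varnothing\}}e^{-\lambda m(K,A)} .
\]
A random closed set $K\subset M$ is a \emph{$\lambda$-loop-catcher} of $\Gamma$ if
\begin{equation}\label{eq:main}
\E\, H_\lambda(K,A)=\P[\Gamma\cap A=\varnothing]\qquad\text{for every compact }A\subset M .
\end{equation}
Let $\Dc_\lambda(K)$ be the union of $K$ and the loops meeting it in an independent Poisson process of intensity $\lambda\mu$. Avoidance probabilities determine the law of a random closed set, so~\eqref{eq:main} says that $\Dc_\lambda(K)$ has the law of $\Gamma$.

\begin{theorem}[Existence and uniqueness]\label{thm:main}
Let $\gamma$ be a Brownian path in $M$ and let $\lambda\ge0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $d\in\{2,3\}$, a $\lambda$-loop-catcher exists if and only if $\lambda\le1$. Its law is unique among all random closed subsets of $M$.
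\item If $d\ge4$, the unique $\lambda$-loop-catcher is $\Gamma$ itself, for every $\lambda$.
\end{enumerate}
\end{theorem}

Part (ii) is easy and is included to complete the list. For $\lambda\le1$, existence and uniqueness also hold for finite unions of independent Brownian paths, with the same proof.

\subsection{Geometry of the loop-catcher}

For $d\in\{2,3\}$ and $\lambda\le 1$, let $K_\lambda$ be the loop-catcher and $\widehat K_\lambda$ its closure in $\hM$.

\begin{theorem}[Monotonicity and the endpoint]\label{thm:structure}
The set $\widehat K_\lambda$ is connected and contains both ends of $\gamma$. For $\lambda'\le\lambda\le1$ there is a coupling with $K_\lambda\subset K_{\lambda'}$. The set $\widehat K_1$ is a simple arc joining the two ends.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:structure} contain \cite[Theorem~1.1]{Cai} and the existence and uniqueness statements of~\cite{CLS}, though not their lattice convergence results. They also define a loop-erased Brownian motion $K_1$ on every transient three-manifold. To our knowledge even this case is new for general curved metrics.

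It is asked in \cite[Section~1.5]{Cai} whether in $\R^3$ the dimension of $K_\lambda$ stays equal to two for all $\lambda<1$. It does not.

\begin{theorem}[Dimension]\label{thm:dim}
There is a universal $c>0$ such that, in every domain of $\R^3$ and for every $\lambda\in(0,1]$, almost surely $\dim_{\mathrm H}K_\lambda\le2-c\lambda$.
\end{theorem}

\subsection{Other diffusions}

Consider an unbounded proper geodesic metric measure space with $|B(x,r)|\asymp r^d$. Suppose it carries a symmetric diffusion whose continuous heat kernel is bounded above and below, for all $t>0$, by expressions of the form
\[
Ct^{-d/w}\exp\bigl\{-c\,(\dist(x,y)^w/t)^{1/(w-1)}\bigr\},\qquad\text{where } 2\le w\le d .
\]
Examples are uniformly elliptic divergence-form operators with measurable coefficients~\cite{Aro}, and Brownian motion on the unbounded Sierpi\'nski carpets of spectral dimension $2d/w\ge2$~\cite{BB}.

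\begin{theorem}\label{thm:general}
Let $M$ be a connected open subset of such a space on which the killed diffusion is transient. Theorems~\ref{thm:main} and~\ref{thm:structure} hold for paths of types \textup{(a)} and \textup{(b)}, with $d\in\{2,3\}$ replaced by $d<2w$ and $d\ge4$ by $d\ge2w$.
\end{theorem}

\subsection{Proof strategies}

\noindent\emph{An exact discretization.}
We observe $W$ at Poisson times and tag some of the steps at random, so that the tags form a finite symmetric Markov chain. This is the splitting method of Athreya--Ney and Nummelin~\cite{AN,Num}, and is close in spirit to the Lyons--Sullivan discretization~\cite{LS}. The bridges and loop measure of the chain are images of the Brownian ones, so no coupling theorem is needed.

\smallskip\noindent\emph{Hittability.}
To pass~\eqref{eq:main} to the limit, we must show that a loop which comes close to a loop-erased path actually hits it. On $\Z^3$ such estimates are due to Kozma~\cite{Koz} and Sapozhnikov--Shiraishi~\cite{SS}, and they underlie~\cite{CLS}. We give a proof that needs no lattice symmetry. If a loop erasure is hard to hit at many scales, then at a moderate cost no sizable loop is attached to it at those scales. But the exchange argument of Lyons, Peres and Schramm~\cite{LPS} shows that the walk erases such loops with overwhelming probability.

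\smallskip\noindent\emph{Comparison.}
Uniqueness comes from Cai's Green function test~\cite{Cai}. We extend the test to compare different intensities: a solution for $\lambda>1$ can be coupled inside $K_1$. It must then fill the whole arc $K_1$, which cannot solve~\eqref{eq:main} for two intensities.

\subsection{Outlook}

The most general statement one could hope for is Theorem~\ref{thm:main} for every transient symmetric Markov process. We do not prove this: our argument uses continuous paths and a Harnack inequality. We also do not treat spaces in which points are nonpolar, where scaling limits of LERW were constructed by Cao~\cite{Cao}. Continuity of the dimension of $K_\lambda$ in $\R^3$ remains open.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:finite} treats finite graphs, Section~\ref{sec:tags} the discretization, and Section~\ref{sec:hit} hittability. Section~\ref{sec:limit} proves existence. Section~\ref{sec:test} completes the proofs of Theorems~\ref{thm:main}, \ref{thm:structure} and~\ref{thm:general}, and Section~\ref{sec:dim} proves Theorem~\ref{thm:dim}.

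\section{Loop-catchers on finite graphs}\label{sec:finite}

\subsection{Bridges, loops and blocks}

Let $Q$ be a symmetric substochastic matrix with spectral radius less than one on a finite set $V$, and let $Z$ be the associated chain. Write $q(\omega)$ for the product of the entries of $Q$ along a path $\omega$. Put $\Gc_U=(I-Q_U)^{-1}$, extended by zero outside $U$, and $\Gc=\Gc_V$. The bridge from $a$ to $b$ has law $q(\omega)/\Gc(a,b)$; it is the Doob transform of $Z$ by $\Gc(\cdot,b)$.

The $Q$-loop measure gives mass $q(\ell)/j$ to each rooted loop $\ell$ of length $j$. Let $\m_U(S,A)$ be the mass of the loops in $U$ meeting $S$ and $A$. Put $\m=\m_V$ and $\sH_\lambda(S,A)=\one_{\{S\cap A=\varnothing\}}e^{-\lambda\m(S,A)}$.

Let $\LE(\omega)=(v_0,\dots,v_l)$ be the chronological loop erasure of $\omega$. The $j$th \emph{block} is the time interval from the first step after the last visit to $v_{j-1}$ (from time $0$ if $j=0$) until the last visit to $v_j$. Its \emph{root} is $v_j$. We use two classical facts; see \cite[Sections~3--5]{Law}. First, for distinct vertices forming a set $S=\{v_1,\dots,v_l\}\subset U$,
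\begin{equation}\label{eq:det}
\prod_j\Gc_{U\setminus\{v_1,\dots,v_{j-1}\}}(v_j,v_j)=e^{\m_U(S,S)} .
\end{equation}
Second, a bridge can be sampled from its loop erasure and an independent $Q$-loop soup of intensity one. Its $j$th block is then a concatenation of the soup loops that visit $v_j$ but no earlier $v_i$.

For $s\le t$, let $E_{s,t}$ be the shortest of the paths $\LE(\omega[0,u])$, $s\le u\le t$. It is an initial segment of all of them. Directly from the definitions:
\begin{equation}\label{eq:block}
\begin{gathered}
\text{if $s$ is in block $j$ and $t$ is in a later block, then $E_{s,t}=(v_0,\dots,v_j)$,}\\
\text{and $\omega$ avoids $E_{s,t}$ from time $t$ on.}
\end{gathered}
\end{equation}

\subsection{The random-walk loop-catcher}

Parts (i) and (iii) below are due to Cai~\cite{Cai}. Part (ii) is in~\cite{Cai} for $\lambda=1$ and in~\cite{CLS} in general. We include a short proof, which applies Cai's deletion rule in chronological order.

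\begin{proposition}\label{prop:finite}
Let $\omega_1,\dots,\omega_r$ be independent bridges and let $0\le\lambda\le1$. They can be coupled with a random set $S\subset V$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\E\,\sH_\lambda(S,A)=\P[\text{no }\omega_i\text{ meets }A]$ for every $A\subset V$;
\item each point of $S$ is the last point of some path $\LE(\omega_i[0,t])$ contained in $S$;
\item if $r=\lambda=1$, then $S$ is the vertex set of $\LE(\omega_1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $(x)_j=x(x+1)\cdots(x+j-1)$. Read the paths one after another, starting with $S=\varnothing$. At a vertex of $S$, move on. At a vertex $v\notin S$, let $D$ be the number of returns of the current path to $v$ before it hits $S$ or ends. Choose $J\in\{0,\dots,D\}$ with probability
\[
\frac{(\lambda)_J}{J!}\,\frac{(1-\lambda)_{D-J}}{(D-J)!}.
\]
Delete the first $J$ excursions from $v$, add $v$ to $S$, and move on. The paths $\xi$ that remain have vertex set $S$. If $\lambda=1$ then $J=D$, which gives (iii). A deleted excursion avoids all vertices retained before $v$, so its deletion changes no later loop erasure. This gives (ii).

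Let $v_1,v_2,\dots$ be the vertices of $\xi$ in order of appearance. The outcomes that produce $\xi$ are obtained by inserting, at the first visit to each $v_j$, an arbitrary list of $J_j$ excursions from $v_j$ avoiding $v_1,\dots,v_{j-1}$. Later insertions avoid $v_1,\dots,v_j$, so the number $D-J$ at $v_j$ is a function of $\xi$. Each outcome therefore has probability
\[
f(\xi)\prod_j\frac{(\lambda)_{J_j}}{J_j!}\prod_{\text{inserted }e}q(e)
\]
for some function $f$. Sum over the lists contained in a set $U\supset S$, using $\sum_J(\lambda)_Jx^J/J!=(1-x)^{-\lambda}$ and~\eqref{eq:det}. The result is $f(\xi)e^{\lambda\m_U(S,S)}$. Dividing by its value at $U=V$ shows that, given $\xi$, all the $\omega_i$ stay in $U$ with probability $\sH_\lambda(S,V\setminus U)$. This proves (i).
\end{proof}

\subsection{Lowering the intensity}

For $\lambda\le1$ the next lemma also follows from the pure-birth generator of \cite[Appendix~A]{Cai}. We need it for $\lambda>1$.

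\begin{lemma}\label{lem:lower}
Let $0\le\lambda'\le\min(\lambda,1)$ and $S\subset V$. There is a random set $S'\supset S$ with $\E\,\sH_{\lambda'}(S',A)=\sH_\lambda(S,A)$ for every $A\subset V$.
\end{lemma}

\begin{proof}
Take the loops meeting $S$ in a soup of intensity $\lambda-\lambda'$, and cut out their maximal segments in $V\setminus S$. A loop rooted at a uniform visit to $S$ has weight $q(\ell)$ divided by its number of visits to $S$. Hence, given their endpoints, the segments are independent bridges in $V\setminus S$. Apply Proposition~\ref{prop:finite} to them in $V\setminus S$, with parameter $\lambda'$. Call the result $C$ and put $S'=S\cup C$.

If $A$ meets $S$, both sides vanish. Otherwise $\m(S',A)=\m(S,A)+\m_{V\setminus S}(C,A)$, so
\[
\E\,\sH_{\lambda'}(S',A)=e^{-\lambda'\m(S,A)}\,\P[\text{no segment meets }A]=e^{-\lambda\m(S,A)} .\qedhere
\]
\end{proof}

\section{A Markov chain inside Brownian motion}\label{sec:tags}

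\subsection{Analytic input}

We treat manifolds and the spaces of Theorem~\ref{thm:general} together, with $w=2$ on a manifold. Put $\alpha=d-w$ if $d>w$, and $\alpha=1/2$ if $d=w$. Then $2\alpha<d$ exactly when $d<2w$.

There are constants $c,C$, and for each compact $F\subset M$ a radius $r_F\le1$, such that the following hold for $B=B(z,r)$ with $z\in F$ and $r\le r_F$.
\begin{enumerate}[label=(A\arabic*)]
\item $cr^d\le|B|\le Cr^d$. The heat kernel killed outside $B$ is at least $cr^{-d}$ on $B(z,r/2)^2$ for $r^w\le t\le2r^w$.
\item $r^{d-w}G_B(x,y)\le C(r/\dist(x,y))^\alpha$ for $x,y\in B$.
\item Positive harmonic functions on $B$ satisfy $\sup\le C\inf$ on $B(z,r/2)$.
\end{enumerate}
On a manifold these are the classical bounds for uniformly elliptic operators~\cite{Aro}, read in normal coordinates. In the setting of Theorem~\ref{thm:general} they follow from \cite[Section~3]{BGK} and chaining along geodesics.

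We also use some standard potential theory. The function $G$ is positive and continuous off the diagonal, and $G(\cdot,y)$ is bounded outside each neighbourhood of $y$. Points are polar, and $\mu$-almost every loop avoids a given polar set. If $d<2w$, every piece of a Brownian path is nonpolar, because its occupation measure has finite energy by (A2). If $d\ge2w$, the trace is polar: compact pieces have finite $w$-dimensional Hausdorff measure, hence zero capacity for the kernel $\dist^{w-d}$. Finally,
\begin{equation}\label{eq:finite}
m(E,A)<\infty\qquad\text{for disjoint closed sets }E,A\subset\hM .
\end{equation}
This is classical in bounded domains. When one set is compact in $M$, it also follows from Lemmas~\ref{lem:tags} and~\ref{lem:loops} below and Fatou's lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $d\ge2w$. Since $\Gamma$ is polar, $\Dc_\lambda(\Gamma)=\Gamma$. Conversely, any loop-catcher $K$ lies in the polar set $\Dc_\lambda(K)$, so no loop meets it and $K=\Dc_\lambda(K)$.
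\end{proof}

From now on $d<2w$. Constants $c,C$ depend only on $d$, $w$ and the constants in (A1)--(A3). A constant $C_0$ may also depend on a fixed compact set and a fixed outer radius.

\subsection{Tags}

Let $(M_n)$ be a compact exhaustion of $M$ and let $\delta=\delta_n\downarrow0$. Let $V=V_n$ be a maximal $2\delta$-separated subset of $M_n$. Choose disjoint cells $I_v\subset B(v,\delta)$, $v\in V$, all of the same volume $\sigma=c\delta^d$. Put $\kappa=\delta^{-w}$ and
\[
P(x,y)=\int_0^\infty\kappa e^{-\kappa t}p(t,x,y)\,dt .
\]
By (A1) there is a constant $\beta>0$ with $P\ge\beta/\sigma$ on each $I_v\times I_v$. Hence
\[
P=R+\sum_v\phi_v\otimes\phi_v,\qquad\phi_v=(\beta/\sigma)^{1/2}\one_{I_v},\qquad R\ge0 .
\]

Mark the time axis of a path or loop by a Poisson process of rate $\kappa$. A step between consecutive marks, from $x\in I_v$ to $y\in I_v$, independently receives the \emph{tag} $v$ with probability $\beta/(\sigma P(x,y))$. At the end of a step tagged $v$, the position of $W$ is uniform in $I_v$, independently of the earlier tags. So the tags form a Markov chain $Z$ with the symmetric transition matrix
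\[
Q(v,v')=\sum_{j\ge0}\langle\phi_v,R^j\phi_{v'}\rangle .
\]
The chain started at $v$ is realized by starting $W$ uniformly in $I_v$.

Let $\tau=\kappa\beta\sigma\asymp\delta^{d-w}$, $\g_U=\Gc_U/\tau$ and $\g=\g_V$. Write $\overline G_U(v,v')$ for the average of $G_U$ over $I_v\times I_{v'}$. Counting tags and using $\sum_{j\ge1}P^j=\kappa G$ gives
\begin{equation}\label{eq:green}
\g(v,v')=\overline G(v,v')+(1+\beta)\tau^{-1}\one_{\{v=v'\}} .
\end{equation}
We take $\delta_n$ so small that $100\delta\le r_{M_n}$, and that $\#V$ and all entries of $\Gc$ lie between $\delta^C$ and $\delta^{-C}$. In statements about the chain, a subset of $M$ stands for its intersection with $V$.

\begin{lemma}\label{lem:tags}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The tags of a Brownian path $\gamma$ form a path $\omega^n$ which, given its endpoints, is a $Q$-bridge. On loops with at least two tags, the image of $\mu$ is the $Q$-loop measure.
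\item Let $\omega^n$ take at each time the value of its latest tag, and initially that of its first. Then $\omega^n\to\gamma$ uniformly in $\hM$, in probability. The tags of $\mu$-almost every loop converge in probability to its trace.
\item Fix a compact set $F$ and $\rho>0$. With probability $1-o(1)$, uniformly in the endpoints, a $Q$-bridge makes no jump longer than $\rho$ from or to $F$. The same holds for $Z$, which moreover does not die in $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Under $\mu_{x,y}$, the positions $x_1,\dots,x_j$ at the marks have intensity $\kappa^{-1}P(x,x_1)\cdots P(x_j,y)$. Expand each inner factor as $R+\sum\phi_v\otimes\phi_v$. The weight of a tag sequence is then its $q$-weight, times a function of its first tag and a function of its last. Now use (B) for a compact set containing all the cells. Under $\mu$, the positions at $j\ge2$ marks have cyclic intensity $j^{-1}\prod_iP(x_i,x_{i+1})$. The same expansion, rooted at a uniformly chosen tagged step, gives the second claim.

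(ii) From any $x\in M_n$, the process $W$ completes a tagged step before leaving $B(x,10\delta)$ with probability at least $c$. Indeed, by (A1) the next two marks can be placed in one cell without leaving this ball, with joint density at least $c\delta^{-2d}$. Also $P(x_1,\cdot)\le2/\sigma$ on half of that cell. Iterating, for small $\rho$, large $n$ and $x\in F$,
\begin{equation}\label{eq:gap}
\P^x[W\text{ leaves }B(x,\rho)\text{ before completing a tagged step}]\le Ce^{-c\rho/\delta}.
\end{equation}
So on compact time intervals the tagged steps of $W$ become dense. The first two thirds of a bridge of fixed duration, and the reversal of its last two thirds, are absolutely continuous with respect to $W$. The tagging rule is reversible, so the same conclusion holds for bridges and loops. This proves (ii).

(iii) By~\eqref{eq:gap}, a long jump or a death from a given vertex of $F$ has exponentially small probability. By symmetry of $Q$, the long jumps into such a vertex have exponentially small total weight. A bridge from $a$ to $b$ uses the step $(v,v')$ on average $\Gc(a,v)Q(v,v')\Gc(v',b)/\Gc(a,b)$ times, and $Z$ uses it $\Gc(a,v)Q(v,v')$ times. The Green functions contribute only powers of $\delta$.
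\end{proof}

\subsection{Estimates at a fixed scale}

In this subsection and the next section, centres lie in a fixed compact set, radii are small and fixed, and $n$ is large in terms of these.

\begin{lemma}\label{lem:green}
Let $B=B(z,r)$. Then
\begin{align}
r^{d-w}\g_B(v,v')&\ge c&&\text{for }v,v'\in B(z,r/3),\label{eq:glow}\\
r^{d-w}\g_B(v,v')&\le C\Bigl(\frac r{\dist(v,v')+\delta}\Bigr)^\alpha&&\text{for }v\in B,\ v'\in B(z,r/2),\label{eq:gup}\\
\max\nolimits_B\g(\cdot,b)&\le C\min\nolimits_B\g(\cdot,b)&&\text{for }b\notin B(z,3r).\label{eq:harnack}
\end{align}
If $x,y\in B(z,r/3)$ and $r'\le r/10$, then $Z$ started at $x$ hits $B(y,r')$ before leaving $B$ with probability at least $c(r'/r)^d$.
\end{lemma}

\begin{proof}
Let $T$ be the time at which $W$ completes its first step with a tag outside $B$, and put $u=G\one_{I_{v'}}/\sigma$. By~\eqref{eq:green}, $\g_B(v,v')=\g(v,v')-\E\,u(W_T)$. The time $T$ comes after the exit from $B(z,0.9r)$. By~\eqref{eq:gap}, with probability $1-o(1)$ it comes before the exit from $B(z,1.1r)$. The function $u$ is superharmonic and is bounded outside $B(z,0.8r)$ uniformly in $n$. Optional stopping gives
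\[
\overline G_{B(z,0.9r)}(v,v')\le\g_B(v,v')-(1+\beta)\tau^{-1}\one_{\{v=v'\}}\le\overline G_{B(z,1.1r)}(v,v')+o(1)
\]
in the respective ranges of $v,v'$. Now (A1) and (A2) give~\eqref{eq:glow} and~\eqref{eq:gup}. Inequality~\eqref{eq:harnack} follows from~\eqref{eq:green} and (A3). The last claim follows from (A1) and~\eqref{eq:gap}.
\end{proof}

By~\eqref{eq:harnack}, an event that occurs at a stopping time before the exit from $B(z,r)$ has comparable probabilities for $Z$ and for a bridge to $b\notin B(z,3r)$.

For $E\subset B$ and $v\in E$, let $e_E(v)$ be the probability that $Z$, started at $v$, leaves $B$ or dies before returning to $E$. The last-exit decomposition reads
\begin{equation}\label{eq:last}
\P^x[Z\text{ hits }E\text{ before leaving }B]=\sum_{v\in E}\Gc_B(x,v)e_E(v).
\end{equation}

\begin{lemma}\label{lem:loops}
Let $U\subset V$, $E\subset B(y,r)$, $E'\subset V\setminus B(y,3r)$ and $x\in B(y,r)$. Then
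\[
\m_U(E,E')\le Cr^{d-w}\,\P^x[Z\text{ hits }E\text{ before leaving }B(y,3r)]\max_{u\in E',\,v\in E}\g_U(u,v).
\]
\end{lemma}

\begin{proof}
A loop meeting both sets can be rooted at a vertex $v\in E$ from which it reaches $E'$ before returning to $E$. Cutting at that visit to $E'$ gives $\m_U(E,E')\le\sum_ve_E(v)\max\Gc_U$, with $e_E$ defined in $B(y,3r)$. Bound $\sum_ve_E(v)$ using~\eqref{eq:last} and~\eqref{eq:glow}.
\end{proof}

\section{Hittability of loop-erased paths}\label{sec:hit}

\subsection{Erasing a macroscopic loop}

The exchange argument in the next proof is that of~\cite{LPS}.

\begin{lemma}\label{lem:trial}
Let $\omega$ be an arbitrary finite path ending at $x$, followed by a bridge from $x$ to $b\notin B(x,27r)$. With probability at least $c_1>0$, before the bridge leaves $B(x,9r)$ there occur times $s\le t\le t'$ with
\[
\dist(\omega_s,\omega_t)\ge r/3\qquad\text{and}\qquad\omega_{t'}\in E_{s,t}.
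\]
\end{lemma}

We call this event a successful \emph{trial} of radius $r$. By~\eqref{eq:block}, it forces $s$ and $t$ into the same block.

\begin{proof}
By~\eqref{eq:harnack} we may replace the bridge by $Z$, and we count time from its start. Put $B=B(x,r)$ and $B'=B(x,r/3)$, and let $T$ be the exit time of $Z$ from $B$. Let $Y$ be an independent copy of the chain, started at a uniform vertex of $B'$ and killed on leaving $B$. Let $\Xi$ count the pairs $(i,j)$ with $i<T$ and $Z_i=Y_j\in B'$.

Put $\Lambda=\tau^2r^{2(w-d)}(r/\delta)^d$, and let $\bar g(v)$ be the average of $\Gc_B(y,v)$ over $y\in B'$. By~\eqref{eq:glow} and~\eqref{eq:gup}, $\bar g\asymp\tau r^{w-d}$ on $B'$. Since $2\alpha<d$, we also have $\sum_{v'\in B'}\Gc_B(v,v')^2\le C\Lambda$. Therefore
\[
\E\,\Xi=\sum_{v\in B'}\Gc_B(x,v)\bar g(v)\ge c\Lambda,\qquad
\E\,\Xi^2\le4\max_{B'}\bar g\sum_{v,v'\in B'}\Gc_B(x,v)\Gc_B(v,v')^2\le C\Lambda^2 .
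\]

For a pair $(i,j)$ counted by $\Xi$, let $L$ be the loop erasure of $\omega$ up to time $i$. Let $I$ be the earliest position on $L$ visited by $Z[i,T)$, and $J$ the earliest visited by $Y$ from time $j$ on. Given the two pasts, these two futures are independent and identically distributed. So $J\le I$ with probability at least $1/2$. The number $\Xi'\le\Xi$ of pairs with $J\le I$ thus satisfies
\[
\P[\Xi'>0]\ge\frac{(\E\,\Xi)^2}{4\,\E\,\Xi^2}\ge c .
\]
If $J\le I$, then the vertex $L(J)$ belongs to $E_{i,T-1}$. Let $s$ be the last visit to $B'$ before $T$, and put $E=E_{s,T-1}\cap B$. The sets $E_{i,T-1}$ increase with $i$, so $Y$ hits $E$ with probability at least $c$.

Let $f(y)$ be the probability, from $y$, of hitting $E$ before leaving $B(x,9r)$. We have shown that the average of $f$ over $B'$ has expectation at least $c$. By~\eqref{eq:last}, \eqref{eq:glow} and~\eqref{eq:gup} in $B(x,9r)$, the minimum of $f$ over $B(x,3r)$ is at least $c$ times this average. By Lemma~\ref{lem:tags}(iii), with probability $1-o(1)$ we have $Z_{T-1}\notin B(x,2r/3)$ and $Z_T\in B(x,3r)$. The Markov property at $T$ finishes the proof, with $t=T-1$.
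\end{proof}

\subsection{Most scales are thick}

Fix a compact set $F$ and a small radius $r_0$, and put $r_j=16^{-j}r_0$. Given $z\in F$ and $\vartheta>0$, call the scale $j$ \emph{thick} for $L\subset V$ if
\[
\P^x[Z\text{ hits }L\text{ before leaving }B(z,8r_j)]\ge\vartheta\qquad\text{for all }x\in B(z,2r_j),
\]
and \emph{thin} otherwise.

\begin{lemma}\label{lem:thick}
There is $\vartheta>0$, independent of $F$ and $r_0$, with the following property. Let $k\ge1$ and let $n$ be large. Let $z\in V\cap F$, and let $\omega$ be a bridge between $a,b\notin B(z,3r_0)$. Except with probability $C_016^{-(d+1)k}$, for every $t$ with $\omega_t\in B(z,r_{k+1}/3)$, more than $k/2$ of the scales $1,\dots,k$ are thick for $\LE(\omega[0,t])$.
\end{lemma}

\begin{proof}
Put $B_*=B(z,r_{k+1})$. The \emph{approach} of a self-avoiding path is its initial segment up to its first entrance to $B_*$. Call the path \emph{bad} if at least $k/2$ of the scales $1,\dots,k$ are thin for its approach. In Steps 1--3, $\omega$ is instead the bridge from $a$ to $z$, and $L$ is the approach of $\LE(\omega)$. We fix a large integer $N$ below.

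\smallskip\noindent\emph{Step 1: quiet scales are rare.}
Let $T_j$ be the first entrance time of $\omega$ to $B(z,r_j)$. Starting at $T_j$, run $N$ trials of radius $r_j/(100N)$, each beginning when $\omega$ leaves the ball of the previous one. Call $j$ \emph{quiet} if all of them fail.

Outside an event of probability $o(1)$, no jump from or to $B(z,r_0)$ exceeds $r_k/(100N)$. The trials at scale $j$ then take place at distances between $0.8r_j$ and $1.1r_j$ from $z$, and before $T_{j+1}$. Lemma~\ref{lem:trial} and successive conditioning give
\begin{equation}\label{eq:quiet}
\P[\text{at least $k/2$ scales are quiet}]\le2^k(1-c_1)^{Nk/2}+o(1).
\end{equation}

\smallskip\noindent\emph{Step 2: a family of loops of small mass.}
Let $\mathcal N$ consist of the loops of the following two kinds:
\begin{enumerate}[label=(\Roman*)]
\item loops that, for some $1\le j\le k$, meet $B(z,2r_j)$ and have diameter at least $r_j/10$;
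\item other loops that meet $L$ and, for some $j\le k$ that is thin for $L$, meet $B(z,2r_j)$ and have diameter at least $r_j/(600N)$.
\end{enumerate}
For a loop of kind (I), take the least such $j$ and cover $B(z,2r_j)$ by $C$ balls of radius $r_j/100$. For $j=1$, Lemma~\ref{lem:loops} with $U=V$ bounds the mass by $C_0$. For $j\ge2$, minimality forces the loop to lie in $B(z,4r_j)$. Lemma~\ref{lem:loops} with $U=B(z,8r_j)$ and~\eqref{eq:gup} then bound the mass by $C$.

A loop of kind (II) at scale $j$ lies in $B(z,2.1r_j)$. Cover this ball by $C(N)$ balls $B(y,r')$, where $r'=r_j/(4000N)$. The loop meets some $L\cap B(y,r')$ and leaves $B(y,3r')$. By Lemma~\ref{lem:loops} and~\eqref{eq:gup}, the mass of these loops for a given $y$ is at most
\[
C(N)\min_{x\in B(y,r')}\P^x[Z\text{ hits }L\text{ before leaving }B(y,3r')].
\]
From any point of $B(z,2r_j)$, the chain reaches $B(y,r')$ inside $B(z,8r_j)$ with probability at least $c(N)$, by Lemma~\ref{lem:green}. Since $j$ is thin, the minimum above is at most $C(N)\vartheta$. Choose $\vartheta=\vartheta(N)$ so that each thin scale contributes mass at most $1$. Then $\mathcal N$ has mass at most $C_0+Ck$, with $C_0$ and $C$ independent of $N$.

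\smallskip\noindent\emph{Step 3: without these loops, thin scales are quiet.}
Sample $\omega$ from $\LE(\omega)$ and an independent soup. Given $\LE(\omega)$, the soup has no loop in $\mathcal N$ with probability at least $e^{-C_0-Ck}$. Suppose this happens and there is no long jump.

If a trial at a thin scale $j$ succeeded, some block would contain two times before $T_{j+1}$ at which $\omega$ is in $B(z,2r_j)$, at positions at least $r_j/(300N)$ apart. The root $v$ of that block, and all earlier roots, are visited before $T_{j+1}$. Hence $v\in L$. One of the two positions is at least $r_j/(600N)$ from $v$, and it lies on a soup loop through $v$. That loop belongs to $\mathcal N$, a contradiction.

So every thin scale is quiet. Taking $N$ to be a large constant in~\eqref{eq:quiet}, we obtain
\begin{equation}\label{eq:bad}
\P^{a\to z}[\LE(\omega)\text{ is bad}]\le e^{C_0+Ck}\bigl(2^k(1-c_1)^{Nk/2}+o(1)\bigr)\le C_016^{-(d+1)k}.
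\end{equation}

\smallskip\noindent\emph{Step 4: all times at once.}
Return to the bridge from $a$ to $b$. Let $T$ be the first time at which $\omega_T\in B(z,r_{k+1}/3)$ and $\LE(\omega[0,T])$ is bad. It suffices to bound $\P[T<\infty]$. After $T$, the approach of the loop erasure does not change as long as $\omega$ stays in $B_*$.

Count the visits to $z$ at which the loop erasure is bad. Their expected number equals $\Gc(a,z)\Gc(z,b)/\Gc(a,b)$ times the probability in~\eqref{eq:bad}. Given $T<\infty$ and $\omega_T=v$, it is at least $\Gc_{B_*}(v,z)\Gc(z,b)/\Gc(v,b)$. Hence
\[
\P[T<\infty]\le C_016^{-(d+1)k}\max_{v\in B(z,r_{k+1}/3)}\frac{\g(a,z)\,\g(v,b)}{\g(a,b)\,\g_{B_*}(v,z)} .
\]
Here $\g_{B_*}(v,z)\ge c$ by~\eqref{eq:glow}. Let $\pi$ be the probability that $Z$ hits $B(z,r_0)$ from $a$. By~\eqref{eq:harnack}, $\g(a,b)\ge c\pi\g(v,b)$. Also by~\eqref{eq:harnack}, $\g(a,z)$ is at most $C$ times the average of $\g(a,\cdot)$ over $B(z,r_0)$, and this average is at most $C_0\pi$ by the Markov property. So the maximum is at most $C_0$.
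\end{proof}

\begin{proposition}[Uniform hittability]\label{prop:hit}
For compact $F$ and $\rho,\theta>0$ there is $\varepsilon>0$ such that the following holds for large $n$. Let $\omega$ be a bridge whose endpoints are at distance at least $\rho$ from $F$. With probability at least $1-\theta$,
\[
\g_{V\setminus\LE(\omega[0,t])}(x,y)\le\theta\,\g(x,y)
\]
for all $t$, all $x\in F$ with $\dist(x,\omega_t)\le\varepsilon$, and all $y$ with $\dist(x,y)\ge\rho$.
\end{proposition}

\begin{proof}
Take $r_0\le\rho/100$ and $\varepsilon=r_{k+1}/10$. Apply Lemma~\ref{lem:thick} at the at most $C_016^{dk}$ points of an $\varepsilon$-net of $V\cap F$. The total failure probability is at most $C_016^{-k}$. Otherwise, for $t$ and $x$ as above, the net point $z$ nearest to $x$ has more than $k/2$ thick scales for $L=\LE(\omega[0,t])$.

A bridge from $x$ to $y$ leaves the balls $B(z,r_j)$ one after another. Barring long jumps, it is in $B(z,2r_j)$ when it leaves $B(z,r_j)$. If $j$ is thick, it then hits $L$ before leaving $B(z,8r_j)$ with probability at least $c\vartheta$, by~\eqref{eq:harnack}. So it avoids $L$ with probability at most $(1-c\vartheta)^{k/2}+o(1)$. This avoidance probability is $\g_{V\setminus L}(x,y)/\g(x,y)$. Take $k$ large.
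\end{proof}

\section{The subsequential limit}\label{sec:limit}

Let $\Gamma$ be the union of the traces of finitely many independent Brownian paths, and let $0\le\lambda\le1$. Condition their tag sequences on their endpoints, and let $S_n$ be the set given by Proposition~\ref{prop:finite}. Along a subsequence, $S_n$ converges in law in the Hausdorff topology of $\hM$. We may assume that the convergence is almost sure. Let $K$ be the intersection of the limit with $M$.

For compact $A\subset M$ and small $s>0$, let $A^{(s)}$ be the closed $s$-neighbourhood of $A$, and put $A_n^{(s)}=V_n\cap A^{(s)}$.

\begin{lemma}\label{lem:sandwich}
For every $\lambda'\ge0$, up to errors that tend to zero in probability,
\[
H_{\lambda'}(K,A^{(s)})\le\sH_{\lambda'}(S_n,A_n^{(s)})\le H_{\lambda'}(K,A).
\]
\end{lemma}

\begin{proof}
Suppose that $K$ avoids $A^{(s)}$. Then $S_n$ eventually does too. A Brownian loop with tags in $S_n$ and in $A^{(s)}$ passes within $\delta$ of both sets. Lemma~\ref{lem:tags}(i), \eqref{eq:finite} and continuity from above give $\limsup\m(S_n,A^{(s)}_n)\le m(K,A^{(s)})$. This proves the first inequality.

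If $K$ meets $A$, then $S_n$ eventually meets $A^{(s)}_n$, and the second inequality is trivial. Otherwise, by monotonicity in $s$, it suffices to work on the event $K\cap A^{(4s)}=\varnothing$. Let $F\subset M$ be compact and contain no end of any of the paths. For $\varepsilon<s$, let $N_n$ be the set of vertices in $F$ within $\varepsilon$ of $S_n$. By Lemma~\ref{lem:tags} and Fatou's lemma,
\[
m(K\cap F^\circ,A)\le\liminf\m(N_n,A^{(s)}_n),
\]
while
\[
\m(N_n,A_n^{(s)})\le\m(S_n,A_n^{(s)})+\m_{V\setminus S_n}(N_n,A_n^{(s)}).
\]
Cover $A^{(s)}$ by finitely many small balls. By Lemma~\ref{lem:loops}, the last term is at most $C(A,s)$ times the maximum of $\g_{V\setminus S_n}$ over $N_n\times A_n^{(s)}$. On this set $\g\le C(A,s)$.

By Proposition~\ref{prop:finite}(ii), each vertex of $N_n$ is within $\varepsilon$ of the last point of a loop erasure $\LE(\omega^n_i[0,t])\subset S_n$. Proposition~\ref{prop:hit} therefore shows that the last term tends to zero in probability, as $n\to\infty$ and then $\varepsilon\to0$. Finally, points are polar, so $m(K\cap F^\circ,A)\uparrow m(K,A)$ as $F$ increases.
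\end{proof}

\begin{proposition}\label{prop:exist}
The set $K$ is a $\lambda$-loop-catcher of $\Gamma$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:finite}(i), $\E\,\sH_\lambda(S_n,A_n^{(s)})$ is the probability that no tag lies in $A^{(s)}$. By Lemma~\ref{lem:tags}(ii), its limit points lie between $\P[\Gamma\cap A^{(s)}=\varnothing]$ and $\P[\Gamma\cap A=\varnothing]$. Lemma~\ref{lem:sandwich} gives
\[
\E\, H_\lambda(K,A^{(s)})\le\P[\Gamma\cap A=\varnothing],\qquad
\P[\Gamma\cap A^{(s)}=\varnothing]\le\E\, H_\lambda(K,A).
\]
Let $s\downarrow0$ and use~\eqref{eq:finite}.
\end{proof}

\section{The Green function test: proof of Theorems~\ref{thm:main}, \ref{thm:structure} and~\ref{thm:general}}\label{sec:test}

\subsection{Uniqueness}

This subsection follows \cite[Sections~1.5 and~4.1]{Cai}. Fix a countable dense set $\mathcal Z\subset M$. For closed $E$ and distinct $x,y\in\mathcal Z$, let
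\[
X_{x,y}(E)=G_{M\setminus E}(x,y)/G(x,y)
\]
be the probability that the bridge from $x$ to $y$ avoids $E$. Let $X(E)$ be the vector of these coordinates. Call $E$ \emph{locally nonpolar} if $E\cap B$ is empty or nonpolar for every open ball $B$. This is a Borel property.

\begin{lemma}\label{lem:regular}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For any $\lambda\ge0$, every $\lambda$-loop-catcher $K$ is almost surely locally nonpolar. For a single path, its closure $\widehat K$ in $\hM$ is connected and contains both ends.
\item If $E,E'$ are closed, $E$ is locally nonpolar and $X(E')\le X(E)$, then $E\subset E'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $K\cap B$ is polar and nonempty. Choose a ball $B'\Subset B$ meeting $K$. Then $m(K,B')\le m(M\setminus B,B')<\infty$, so with positive conditional probability $\Dc_\lambda(K)\cap B'=K\cap B'$. This is impossible, because $\Gamma$ is locally nonpolar.

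Similarly, by~\eqref{eq:finite}, any closed $A\subset\hM$ disjoint from $\widehat K$ is avoided by the closure of $\Dc_\lambda(K)$ with positive conditional probability. That closure is connected and contains both ends. So $A$ can neither separate $\widehat K$ nor contain an end.

(ii) Suppose that $z\in E\setminus E'$. Choose $y\in\mathcal Z$ close to $z$ and a ball $B\ni z$, away from $y$, on which $G_{M\setminus E'}(\cdot,y)$ is bounded below by a positive constant. The same bound holds for $G_{M\setminus E}(\cdot,y)$ on $\mathcal Z\cap B$. Hence $B\setminus E$ is nonempty, and by continuity the bound holds on all of it. Started there, $W$ hits $E$ before leaving $B$ with positive probability. But $G_{M\setminus E}(W_t,y)\to0$ almost surely as $t$ increases to the hitting time, a contradiction.
\end{proof}

For a finite list $I$ of pairs, with repetitions allowed, let $X_I$ be the product of the corresponding coordinates. For $\lambda\le1$, Proposition~\ref{prop:exist} gives a $\lambda$-loop-catcher $C_I^\lambda$ of the corresponding independent bridges. It is compact, and $\E\, H_\lambda(C_I^\lambda,E)=X_I(E)$ for compact $E$. By monotone convergence this holds for closed $E$. If $K$ is any $\lambda$-loop-catcher of $\Gamma$, then Fubini's theorem and the symmetry of $H_\lambda$ give
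\begin{equation}\label{eq:moments}
\E\, X_I(K)=\E\, H_\lambda(K,C_I^\lambda)=\P[\Gamma\cap C_I^\lambda=\varnothing],
\end{equation}
with $C_I^\lambda$ independent of $K$ and $\Gamma$. These moments determine the law of $X(K)$. By Lemma~\ref{lem:regular}, $X$ is a Borel injection on a Borel set that carries the law of $K$. The Lusin--Souslin theorem then determines the law of $K$. This proves uniqueness for $\lambda\le1$.

\subsection{The comparison principle}

\begin{proposition}\label{prop:compare}
Let $K$ be a $\lambda$-loop-catcher of $\Gamma$ for some $\lambda\ge0$, and let $0\le\lambda'\le\min(\lambda,1)$. There is a coupling with $K\subset K_{\lambda'}$.
\end{proposition}

\begin{proof}
We first show that for every closed $E$ there is a law $\Pi_E$ of a vector $Y$ with coordinates in $[0,1]$ such that
\begin{equation}\label{eq:Pi}
Y\le X(E)\quad\text{a.s.},\qquad\E\, Y_I=\E\, H_\lambda(C_I^{\lambda'},E)\quad\text{for all }I .
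\end{equation}
Here $Y_I$ is the product of the coordinates listed in $I$.

Let $A$ be compact, and let $S_n'\supset A_n^{(s)}$ be given by Lemma~\ref{lem:lower}. Let $Y^n_{x,y}$ be the conditional probability, given $S_n'$, that the tags of an independent bridge from $x$ to $y$ avoid $S_n'$. Then $Y^n_{x,y}\le X_{x,y}(A)+o(1)$ by Lemma~\ref{lem:tags}(ii). Let $C_n$ be the discrete set of Section~\ref{sec:limit} for the list $I$ and the parameter $\lambda'$, independent of $S'_n$. Proposition~\ref{prop:finite} and Lemma~\ref{lem:lower} give
\[
\E\, Y^n_I=\E\,\sH_{\lambda'}(C_n,S_n')=\E\,\sH_\lambda(C_n,A_n^{(s)}).
\]
By Lemma~\ref{lem:sandwich} and uniqueness, all limit points of the right side lie between $\E\, H_\lambda(C_I^{\lambda'},A^{(s)})$ and $\E\, H_\lambda(C_I^{\lambda'},A)$. Take weak limits of the law of $Y^n$, as $n\to\infty$ and then $s\downarrow0$. This gives $\Pi_A$. A further weak limit along $A=E\cap M_j$ gives $\Pi_E$. Its moments are Borel in $E$, so $\Pi$ is a Markov kernel.

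Given $K$, sample $Y$ from $\Pi_K$. By~\eqref{eq:Pi}, \eqref{eq:main} and~\eqref{eq:moments},
\[
\E\, Y_I=\E\, H_\lambda(K,C_I^{\lambda'})=\P[\Gamma\cap C_I^{\lambda'}=\varnothing]=\E\, X_I(K_{\lambda'}).
\]
So we may realize $Y$ as $X(K_{\lambda'})$. Then $X(K_{\lambda'})\le X(K)$, and Lemma~\ref{lem:regular} gives $K\subset K_{\lambda'}$.
\end{proof}

\subsection{Non-existence for $\lambda>1$}

From now on $\gamma$ is a single path. Deducing simplicity from hittability is a method going back to Schramm~\cite{Sch}; see also~\cite{Koz,SS}.

\begin{proposition}\label{prop:simple}
The set $\widehat K_1$ is a simple arc joining the ends of $\gamma$.
\end{proposition}

\begin{proof}
Parametrize $\gamma$ by $[0,1]$ and measure oscillations in a fixed metric on $\hM$. Let $\eta^n(t)$ be the root of the block of $\omega^n$ that contains $t$. On an interval where $\eta^n$ is not constant, $\omega^n$ visits all its values. So $\eta^n$ oscillates no more than $\omega^n$ on any interval. Along a subsequence, $(\omega^n,\eta^n)$ therefore converges in law to $(\gamma,\eta)$, where $\eta$ is a continuous curve joining the ends, and $\eta(t)\in\gamma[0,t]\cap\gamma[t,1]$. By Propositions~\ref{prop:finite}(iii) and~\ref{prop:exist}, the part of its trace in $M$ is $K_1$.

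We must show that $\eta(s)=\eta(t)$, $s<t$, forces $\eta$ to be constant on $[s,t]$. The common value is visited twice by $\gamma$, so it is not an end. Fix $\rho>0$ and a compact $F\subset M$ containing no end. It suffices to show that the following event has vanishing probability as $n\to\infty$ and then $\varepsilon\to0$: for some $s<t$, the vertex $\eta^n(t)$ is in $F$ and within $\varepsilon$ of $\eta^n(s)$, and $\eta^n$ oscillates by more than $10\rho$ on $[s,t]$.

Let $T_1,T_2,\dots$ be the successive times at which $\omega^n$ has moved by $\rho$. Their number is tight. On the event above, let $T_i$ be the first and $T_j$ the last of them in $[s,t]$. With probability $1-o(1)$ all jumps are smaller than $\rho$, and then $\eta^n$ oscillates by at most $3\rho$ on each of $[s,T_i]$ and $[T_j,t]$. So $T_i$ and $T_j$ lie in different blocks. By~\eqref{eq:block}, $E=E_{T_i,T_j}$ contains $\eta^n(s)$ and is avoided from time $T_j$ on. Yet from that time on, $\omega^n$ does visit a vertex of $F$ within $\varepsilon$ of $E$, namely $\eta^n(t)$.

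Fix $i<j$ and condition on the endpoints $a,b$ of $\omega^n$. The set $E$ is known at time $T_j$, and each of its vertices is the last point of an earlier loop erasure contained in $E$. At the first visit from time $T_j$ on to a vertex $x\in F$ within $\varepsilon$ of $E$, the conditional probability of avoiding $E$ thereafter is $\g_{V\setminus E}(x,b)/\g(x,b)$. By Proposition~\ref{prop:hit}, for small $\varepsilon$ this is at most $\theta$ outside an event of probability $\theta+o(1)$. Sum over $i,j\le N$, let $\theta\to0$, and then let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:structure} and~\ref{thm:general}]
The case $d\ge2w$ was settled in Section~\ref{sec:tags}. For $d<2w$ and $\lambda\le1$ we have proved existence and uniqueness. Theorem~\ref{thm:structure} follows from Lemma~\ref{lem:regular} and Propositions~\ref{prop:compare} and~\ref{prop:simple}.

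Suppose that $K$ is a $\lambda$-loop-catcher with $\lambda>1$. By Proposition~\ref{prop:compare} we may assume $K\subset K_1$. Then $\widehat K$ is a connected subset of the arc $\widehat K_1$ containing both its ends, so $K=K_1$. Subtracting the two versions of~\eqref{eq:main} gives
\[
\E\Bigl[\one_{\{K_1\cap A=\varnothing\}}\bigl(e^{-m(K_1,A)}-e^{-\lambda m(K_1,A)}\bigr)\Bigr]=0
\]
for every compact $A$. The set $K_1$ is closed and has zero volume, so it avoids some closed ball $A$ with positive probability. On that event $m(K_1,A)$ is finite by~\eqref{eq:finite}. It is also positive, because $K_1$ is nonpolar and the heat kernel is positive. This is a contradiction.
\end{proof}

\section{The dimension of the three-dimensional loop-catcher}\label{sec:dim}

The idea is that at many scales, a fixed fraction of the Brownian time spent near $K_\lambda$ belongs to loops of that scale. The final count is a mean-porosity argument in the spirit of~\cite{KR}.

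\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Write $K=K_\lambda$. It suffices to treat $K\cap F$, where $F\subset M$ is compact and contains no end. Take $r_0$ small and $r_j=16^{-j}r_0$. Let $D_j(x)$ be the half-open cube of the grid $r_j\Z^3$ containing $x$. Define
\[
\nu(dx)=\lambda\,\mu_{x,x}[\ell\cap K\ne\varnothing]\,dx,\qquad
\nu_j(dx)=\lambda\,\mu_{x,x}[\ell\cap K\ne\varnothing,\ \diam\ell\le4r_j]\,dx .
\]
Thus $\nu$ is the conditional expectation, given $K$, of the total occupation measure of the attached loops.

\smallskip\noindent\emph{Step 1: many scales carry loops.}
Apply Lemma~\ref{lem:thick} on a net of a neighbourhood of $F$, use Proposition~\ref{prop:finite}(ii), and let $n\to\infty$. Except with probability $C_016^{-k}$, every $x\in K\cap F$ is then within $r_{k+1}$ of a point $z$ such that the following holds for at least $k/2$ scales $j\le k$. From anywhere in $B(z,2r_j)$, Brownian motion hits $K$ before leaving $B(z,9r_j)$ with probability at least $\vartheta$.

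Let such a path continue to $\partial B(z,9r_j)$ and then return to its starting point inside $B(z,32r_j)$. The return has weight at least $c/r_j$, and the resulting loop has diameter in $(4r_j,4r_{j-1}]$. Since $D_j(x)\subset B(z,2r_j)$, the cube $D_j=D_j(x)$ satisfies
\begin{equation}\label{eq:gain}
\nu_{j-1}(D_j)-\nu_j(D_j)\ge c\lambda r_j^2 .
\end{equation}
By Borel--Cantelli, almost surely for all large $k$ and all $x\in K\cap F$, \eqref{eq:gain} holds for at least $k/2$ scales $j\le k$.

\smallskip\noindent\emph{Step 2: few scales carry much mass.}
By~\cite{CT}, Brownian occupation measure in $\R^3$ is a constant multiple of the Hausdorff measure on the trace with gauge $r^2\log\log(1/r)$. Distinct soup loops spend no time on each other's traces. Hence $\nu$ is bounded by the conditional expectation of a measure on $\Dc_\lambda(K)$ that has the law of the occupation measure of $\gamma$.

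Fix $z\in F$ and put
\[
\Phi=\sum_{j=1}^kr_j^{-2}\one_{D_j(z)},\qquad u(x)=(|x-z|^2+r_k^2)^{-1/4}.
\]
A direct computation gives $\Delta u\le-\frac14u/(|x-z|^2+r_k^2)\le-c\Phi u$. By (B), the part of $\gamma$ that matters is a mixture of bridges, each a Doob transform by a function $h$ that is positive and harmonic in $B(z,r_0)$. Let $\varkappa$ be the infimum of $u/h$ on $D_1(z)$. For a small universal $c$, the process $(u/h+\varkappa)(\gamma_t)\exp\{c\int_0^t\Phi(\gamma_s)\,ds\}$ is a supermartingale. Starting it at the first entrance to $D_1(z)$ and using Harnack's inequality gives $\E\exp\{c\int\Phi(\gamma_t)\,dt\}\le C4^k$. By Jensen's inequality,
\[
\E\exp\Bigl\{c\sum_{j=1}^kr_j^{-2}\nu(D_j(z))\Bigr\}\le C4^k .
\]
Take a union bound over the $C_016^{3k}$ cubes of level $k$ meeting $F$, and apply Borel--Cantelli. We obtain a universal $\Lambda$ such that, almost surely for all large $k$ and all $x\in F$, at most $k/4$ scales $j\le k$ have $\nu(D_j(x))>\Lambda r_j^2$.

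\smallskip\noindent\emph{Step 3: counting.}
By Steps 1 and 2, for large $k$ every $x\in K\cap F$ has at least $k/4$ scales $j\le k$ with $\nu_{j-1}(D_j)\ge(1+c\lambda)\nu_j(D_j)$. Sum over the cubes $D_k$ that meet $F$ and have $\nu_{k-1}(D_k)>0$, writing $D_j$ for their ancestors. Summing out one level at a time gives
\[
\sum_{D_k}\nu_{k-1}(D_k)\prod_{j=1}^{k-1}\frac{\nu_{j-1}(D_j)}{\nu_j(D_j)}\le\sum_{D_1\cap F\neq\varnothing}\nu_0(D_1)<\infty .
\]
Every ratio is at least one. So the number of cubes $D_k$ that meet $K\cap F$ and satisfy~\eqref{eq:gain} at level $k$ is $O\bigl(r_k^{-2}(1+c\lambda)^{-k/4}\bigr)$. By Step 1, every point of $K\cap F$ lies in such cubes for infinitely many $k$. Therefore
\[
\dim_{\mathrm H}(K\cap F)\le2-\frac{\log(1+c\lambda)}{4\log16},
\]
which proves the theorem.
\end{proof}

\end{document}
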